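\documentclass[11pt,a4paper,oneside,reqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\TT}{\mathcal T}
\newcommand{\DD}{\mathcal D}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cX}{\mathcal X}
\newcommand{\bj}{\mathbf j}
\newcommand{\bv}{\mathbf v}
\newcommand{\bmid}{\mathbf m}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title{Nonlinear Universal Optimality of the Triangular Lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove crystallization in the plane for a general class of many-body energies. Identical particles are the sources of a scalar field $\phi$, and their energy is the optimal value of an integral $\int G(\phi)-K(|\nabla\phi|)$, with $G$ an arbitrary concave function and $K$ an arbitrary convex one. The class contains the Poisson--Boltzmann, Thomas--Fermi, Born--Infeld and $p$-Laplace models.

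There are three results, valid on every flat torus and at every density: (1) no configuration has less energy per particle than the triangular lattice; (2) under a nondegeneracy condition, the excess energy controls the squared deviations of the distances between neighbors, so that only the lattice attains the bound; (3) both statements hold for point nuclei in planar Thomas--Fermi theory. The Abrikosov lattice problem is a special case, and the proof does not use a computer.

The potential of the regular hexagon is folded onto the Voronoi cells without increasing its gradient. A balance of torques, and the convexity of the field lines in the hexagon, then reduce the problem to one inequality for Voronoi diagrams in which $G$ and $K$ no longer appear.
\end{abstract}

\section{Introduction}

\subsection{The setting}
Charged rods in an electrolyte, vortices in a superconductor and cylinders in a copolymer melt all tend to form triangular lattices. The forces in these systems are different, but in each of them the particles interact through a surrounding medium. If the medium responds linearly, the energy is a sum over pairs. In general it does not, and the energy then depends on all positions at once through a nonlinear partial differential equation.

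Bourne, Peletier and Theil \cite{BPT} proved crystallization for one many-body system, in which the interaction is an optimal transport cost; see also \cite{BC}. Their argument, like the theorem of L.~Fejes T\'oth \cite{FT} behind it, uses the fact that this cost is a sum of explicit moments of polygons. They also conjectured that the lattice remains optimal for a family of $p$-Laplace energies, which joins optimal transport to the Coulomb energy of Sandier and Serfaty \cite{SS}. Here there is no formula for the energy, not even for the energy of the lattice.

In this paper we show that no formula is needed: the triangular lattice is optimal for every convex isotropic response of the medium. Let $\T$ be a flat two-dimensional torus and $Z\subset\T$ a set of $n$ points. For $a\ge0$ let $Z_a$ be the union of the closed discs of radius $a$ centered on $Z$. The discs may overlap, and $a=0$ describes point particles. The energy of $Z$ is
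\begin{equation}\label{E}
E(Z)=\sup_\phi\Big\{\int_\T\big[G(\phi)-K(|\nabla\phi|)\big]+\sum_{z\in Z}\Lambda(\phi(z))\Big\},
\end{equation}
where $\phi$ ranges over the Lipschitz functions that are constant on each disc. We assume that
\begin{itemize}
\item $K:[0,\infty)\to[0,\infty]$ is convex, lower semicontinuous, finite near $0$, and $K(0)=0$;
\item $G:\R\to\R$ is concave;
\item $\Lambda:\R\to[-\infty,\infty)$ is any function that is not identically $-\infty$.
\end{itemize}

For $\Lambda(s)=-qs$ each particle carries a charge $q$. In this case \eqref{E} is the Legendre dual of the problem of minimizing
\[
\int_\T K^*(|\bj|)+J(\mu)\qquad\text{subject to}\qquad\dv\bj=q\sum_{z\in Z}\delta_z-\mu,
\]
with the charges free to spread over their discs. Here $K^*$ is the convex conjugate of $K$, $\bj$ is the displacement field, $\mu$ is the density of screening charge, and $J(\mu)=\sup_s(G(s)-\mu s)$ is its local energy. Some examples are the following.
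\[
\begin{array}{lll}
K(g)&G(s)&\text{model}\\\hline
g^2/2&s&\text{jellium, Abrikosov vortices}\\
g^2/2&-\cosh s\ \text{ or }\ -e^{-s}&\text{Poisson--Boltzmann, with or without salt}\\
g^2/2&-\frac{m-1}m(s_-)^{m/(m-1)}&\text{Thomas--Fermi, }J(\mu)=\mu^m/m\\
1-\sqrt{1-g^2}&s&\text{Born--Infeld}\\
g^p/p&s&\text{the energy $S^p$ of \cite{BPT}}\\
0\text{ on }[0,1],\ \infty\text{ beyond}&s&\text{$1$-Wasserstein distance}
\end{array}
\]
If the ions are excluded from disjoint discs, one subtracts $\pi a^2G$ from $\Lambda$. Grounded discs correspond to $\Lambda(0)=0$ and $\Lambda=-\infty$ elsewhere.

\subsection{Setting up the results: Normalization}
The hypotheses are invariant under dilations, so we may fix the density. Put $h=\sqrt3/2$. Let $\TT$ be the triangular lattice generated by $(2h,0)$ and $(h,3/2)$. Its Voronoi cell $H$ is a regular hexagon with inradius $h$ and circumradius $1$. Throughout we assume that
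\[
|\T|=n|H|,\qquad 0\le a<h.
\]
The second condition says that the discs of the lattice itself are disjoint. The energy of one hexagon is
\begin{equation}\label{EH}
E_H=\sup_w\Big\{\int_H\big[G(w)-K(|\nabla w|)\big]+\Lambda(w(0))\Big\},
\end{equation}
over Lipschitz functions that are constant on $\overline{B_a(0)}$. No condition is imposed on $\partial H$.

We identify $Z$ with its periodic lift to $\R^2$ and fix a periodic Delaunay triangulation of it. The \emph{defect} of $Z$ is
\[
\DD(Z)=\sum_e\min\{1,(|e|-2h)^2\},
\]
where the sum is over the $3n$ edges in one period. If $\DD(Z)=0$, then all triangles are equilateral with side $2h$, and $Z$ is congruent to $\TT$.

\subsection{Results}

\begin{theorem}\label{th1}
For all $K$, $G$, $\Lambda$, $\T$ and $Z$ as above,
\[
E(Z)\ge nE_H .
\]
Equality holds if $Z$ is congruent to $\TT$.
\end{theorem}

Uniqueness can fail in this generality, for instance when each charge is completely screened within a distance less than $h$. It holds if the screening density $G'(u)$ of the lattice vanishes nowhere and $K'(0)=0$. The latter condition is equivalent to $K^*>0$ on $(0,\infty)$.

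\begin{theorem}\label{th2}
There is an absolute constant $c_1>0$ with the following property. Let $G\in C^1$ and $K(g)/g\to\infty$ as $g\to\infty$. Then
\begin{equation}\label{stab}
E(Z)\ge nE_H+c_1K^*(\gamma/50)\,\DD(Z)\qquad\text{for all $\T$ and $Z$}
\end{equation}
in each of the following cases:
\begin{itemize}
\item[(a)] $a>0$, the supremum \eqref{EH} is attained, and $\gamma=\min_H|G'(u)|$ for a certain maximizer $u$;
\item[(b)] $a\ge0$ and $\gamma=\inf_\R|G'|$.
\end{itemize}
In particular, if $K^*(\gamma/50)>0$ and $E(Z)=nE_H<\infty$, then $Z$ is congruent to $\TT$.
\end{theorem}

Point charges with $K(g)=g^2/2$ have infinite self-energy, which we subtract in the usual way. Fix $q>0$. For $0\le\mu\in L^3(\T)$ with $\int\mu=nq$, let $\Delta\phi_\mu=q\sum_{z}\delta_z-\mu$, and define
\[
W(Z,\mu)=\lim_{a\to0}\Big\{\frac12\int_{\T\setminus Z_a}|\nabla\phi_\mu|^2+\frac{nq^2}{4\pi}\log a\Big\},\qquad
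E^{\rm TF}(Z)=\inf_\mu\Big\{\frac1m\int_\T\mu^m+W(Z,\mu)\Big\}.
\]
The exponent $m=5/3$ describes parallel lines of nuclear charge in a three-dimensional electron gas. Let $e^{\rm TF}$ be the value of $E^{\rm TF}$ for one point on $\R^2/\TT$.

\begin{theorem}\label{th3}
Let $1<m\le2$ and $q>0$. There is $\kappa>0$, depending only on $m$ and $q$, such that for all $\T$ and $Z$
\[
E^{\rm TF}(Z)\ge n\,e^{\rm TF}+\kappa\,\DD(Z).
\]
Thus $E^{\rm TF}(Z)=ne^{\rm TF}$ if and only if $Z$ is congruent to $\TT$. The same statements hold for the jellium energy $W(Z,q/|H|)$.
\end{theorem}

\subsection{Discussion}

\emph{Pair interactions.} Cohn and Kumar \cite{CK} conjectured that $\TT$ is optimal for all completely monotone pair potentials. A proof has been given in a recent preprint \cite{OA1}. It relies on Fourier analysis, which does not apply to the nonlinear energies \eqref{E}. Neither that theorem nor Theorem~\ref{th1} contains the other. They meet in the linear models, such as jellium and the case $m=2$ of Theorem~\ref{th3}.

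\emph{The Abrikosov lattice.} The closest earlier work concerns jellium. A direct proof of the Sandier--Serfaty conjecture was given in \cite{OA2}. Muratov and Simon \cite{MS1} have announced uniqueness and rigidity, and also the analogous results for the kernel $1/|x|$ \cite{MS2}. The jellium case of Theorem~\ref{th3} is therefore not a new statement. Those papers use duality, with a trial potential assembled along the rays of the Voronoi cells, and we share this starting point. The function $\bar\psi$ in Section~\ref{sec:angle} is the angle used in \cite{MS1}. They then verify local inequalities for an explicit potential by interval arithmetic. We construct a different trial potential, for which qualitative properties of the field suffice.

\emph{Nonlinear models.} Periodicity in a nonlinear density functional model was proved in one dimension by Blanc and Le Bris \cite{BLB}; see the review \cite{BL}. In the plane, the case $m=2$ was treated among lattices by B\'etermin and Zhang \cite{BZ}. We know of no earlier proof of crystallization in the plane for the Poisson--Boltzmann or Born--Infeld models, or for Thomas--Fermi theory with $m\ne2$. For $K(g)=g^p/p$, Theorem~\ref{th1} gives the periodic form of the conjecture in \cite{BPT}. For grounded discs it also gives the periodic form of the compliance conjecture of \cite{BSV}, which is listed as open in \cite{BB}.

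\emph{Borrowed ideas.} Moving angular pieces of a symmetric function without stretching them is the idea of Dubinin's dissymmetrization \cite{Du}. We carry it out on the Voronoi graph instead of a circle. The counting of sign changes in Lemma~\ref{lem:cell} is modeled on the proof of the Rad\'o--Kneser--Choquet theorem \cite{Dur}. The use of Euler's formula goes back to Fejes T\'oth.

\emph{What is not covered.} The class \eqref{E} does not contain the von Weizs\"acker gradient correction, the full Ginzburg--Landau functional, or the concave penalty on the masses in \cite{BPT}.

\section{Preliminaries}

\subsection{The potential of the hexagon}
In this section $0<a<h$ and the pair $(G,K)$ is \emph{regular}. By this we mean that $\xi\mapsto K(|\xi|)$ is smooth, with Hessian between two positive multiples of the identity, and that $G$ is smooth and concave, with $G(0)=0$ and $0<G'\le\gamma_0$.

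Let $u$ be the unique maximizer of $\int_HG(u)-K(|\nabla u|)$ among functions that vanish on $\overline{B_a}$. It has the symmetries of $H$. By reflection it extends to a $\TT$-periodic solution of
\begin{equation}\label{EL}
-\dv\bj=G'(u),\qquad\bj=K'(|\nabla u|)\frac{\nabla u}{|\nabla u|},
\end{equation}
outside the discs, smooth up to their boundaries \cite{GT}.

We use Cartesian coordinates $(x,y)$ and polar coordinates $(r,\theta)$. Let $H_0$ be the triangle with vertices $0$, $\bmid=(h,0)$ and $\bv=(h,\frac12)$; it is one twelfth of $H$. We call $[0,\bmid]$ its \emph{base}, $[\bmid,\bv]$ its \emph{wall}, and $[0,\bv]$ its \emph{hypotenuse}. The function $u$ is even with respect to each of these sides. The ray of angle $\theta$ meets the wall at $r=\rho_0(\theta):=h/\cos\theta$. We extend $u|_{H_0}$ to the sector $0\le\theta\le\pi/6$ by
\[
U(x,y)=u(\min\{x,h\},\min\{y,\tfrac12\}).
\]
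Since $u_x=0$ on the wall and $\nabla u(\bv)=0$, the function $U$ is $C^1$ for $r>a$. For $t\in(0,\frac12)$ we write
\begin{gather*}
\delta=\tfrac12-t,\qquad\theta_t=\arctan(t/h),\qquad r_t=\rho_0(\theta_t),\qquad\sigma_t=\tfrac\pi6-\theta_t,\\
\hat G(t)=G(u(h,t)),\qquad\hat K(t)=K(u_y(h,t)).
\end{gather*}
A \emph{$t$-curve} $C$ is a continuous, piecewise $C^1$ polar graph $r=r_C(\theta)$, $0<\theta\le\pi/6$, that coincides with the line $y=t$ for $\theta\le\theta_t$ and satisfies $r_C\le\rho_0$ for $\theta\ge\theta_t$. We denote its length element by $\lambda_C(\theta)\,d\theta$ and set $r_C(0)=\infty$.

\begin{lemma}[The field in the hexagon]\label{lem:cell}\leavevmode
\begin{itemize}
\item[(i)] $K'(|\nabla u|)\le\gamma_0/(2a)$.
\item[(ii)] In $H_0$ we have $u_x,u_y,u_\theta\ge0$. Moreover $u_r>0$ in $H_0\setminus\overline{B_a}$, except at $\bmid$ and $\bv$.
\item[(iii)] The level set $C_t=\{U=u(h,t)\}$ is a $t$-curve, and $|\nabla U|\ge u_y(h,t)>0$ on it.
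\item[(iv)] $\hat K(t)\le\frac\delta2\,\hat G'(t)$.
\item[(v)] $\hat G(0.46)-\hat G(0.25)\ge K^*\big(G'(u(\bv))/50\big)$.
\end{itemize}
\end{lemma}

The next lemma is the conservation law that comes from rotational invariance. Put
\[
F=G(U)-K(|\nabla U|),\qquad A(\theta)=\int_0^{\rho_0(\theta)}F(r,\theta)\,r\,dr .
\]

\begin{lemma}[Balance of torques]\label{lem:torque}
There is a function $N\ge0$ with $N(0)=N(\pi/6)=0$ such that
\[
A(\theta)=A(0)+\int_0^{h\tan\theta}y\,F(h,y)\,dy-N(\theta).
\]
\end{lemma}

\subsection{The Voronoi graph}
By Euler's formula the Delaunay triangulation has $2n$ triangles and $3n$ edges per period. A \emph{flag} is a triangle $T$ together with one of its sides $e$; there are $6n$ flags. Let $R_T$ be the circumradius of $T$, let $d=|e|/2$, and let $\alpha$ be $\pi/2$ minus the angle of $T$ opposite to $e$. Then $d=R_T\cos\alpha$, and the three angles $\alpha$ of a triangle add up to $\pi/2$. A prime will denote the other flag $(T',e)$ at $e$. The Delaunay property says that $\alpha+\alpha'\ge0$.

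The Voronoi edge dual to $e$ joins the circumcenters of $T'$ and $T$, and may be a single point. We parametrize it by the signed angle $s\in[-\alpha',\alpha]$ that it makes with $e$ as seen from an endpoint of $e$. Both endpoints give the same parameter. The distance to $Z$ along the edge is $\rho=d/\cos s$. Let $\Gamma$ be the union of the Voronoi edges in $\T$. Then
\begin{equation}\label{sums}
\int_\Gamma ds=6n\cdot\frac\pi6,\qquad\int_\Gamma\rho^2\,ds=|\T|=6n\int_0^{\pi/6}\rho_0^2\,d\theta .
\end{equation}

\subsection{A dissymmetrized form of Fejes T\'oth's theorem}
Let $\psi:\Gamma\to[0,\pi/6]$ be given. For a function $f$ on the sector, with a prescribed trace on the wall, define
\begin{align*}
\cX[f]={}&2\int_\Gamma\Big(\int_0^{h\tan\psi}yf(h,y)\,dy+\int_{\rho_0(\psi)}^\rho f(r,\psi)\,r\,dr\Big)ds\\
&-12n\int_0^{\pi/6}\!\int_0^{h\tan\theta}yf(h,y)\,dy\,d\theta .
\end{align*}
This functional is linear, and $\cX[1]=0$ by \eqref{sums}. The values of $f$ in $H_0\setminus\text{wall}$ enter only with a negative sign. For a $t$-curve $C$ put
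\begin{align*}
\cA(t)&=\cX[\one_{\{y>t\}}],\\
\cB(C)&=2\int_\Gamma\Big(t\one_{\{\psi>\theta_t\}}+\lambda_C(\psi)\big(\one_{\{\rho>r_C(\psi)\}}-\one_{\{\psi>\theta_t\}}\big)\Big)ds-12n\,t\sigma_t .
\end{align*}
One can think of $\cA$ as the area gained by a superlevel set, and of $\cB$ as the length gained by its boundary. We write $[x]=\min\{\max\{x,0\},\pi/6\}$.

\begin{lemma}[The angle function]\label{lem:angle}
There is an absolute constant $c_0>0$ such that for every $Z$ there is a continuous function $\psi:\Gamma\to[0,\pi/6]$ with the following properties.
\begin{itemize}
\item[(i)] On each edge, either $\psi\equiv\pi/6$ or $\psi=[\max\{b+s,b'-s\}]$ with constants $b,b'$.
\item[(ii)] $\rho\le h$ almost everywhere on $\{\psi=0\}$.
\item[(iii)] For every $t\in(0,\frac12)$ and every $t$-curve $C$,
\[
\cA(t)-\tfrac\delta2\,\cB(C)\ge c_0\,t^2\delta^2\,\DD(Z).
\]
\end{itemize}
\end{lemma}

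The function $\psi$ depends only on $Z$. By (i), on each edge it takes every value in $(0,\pi/6)$ at most twice, and with slope $\pm1$. Hence
\begin{equation}\label{twice}
\int_{\text{edge}}k(\psi)\,ds\le2\int_0^{\pi/6}k(\theta)\,d\theta\qquad\text{if $k\ge0$ and }k(0)=k(\pi/6)=0 .
\end{equation}

\section{Proofs of Theorems \ref{th1} and \ref{th2}}

We first treat regular pairs. The lemmas are proved in Section~\ref{sec:lemmas}.

\begin{proposition}\label{prop}
Let $(G,K)$ be regular and $0<a<h$. There is a Lipschitz function $\phi$ on $\T$ that vanishes on $Z_a$ and satisfies $0\le\phi\le\max u$, $|\nabla\phi|\le\max|\nabla u|$, and
\[
\int_\T G(\phi)-K(|\nabla\phi|)\ge n\int_H\big[G(u)-K(|\nabla u|)\big]+c_1K^*\big(G'(u(\bv))/50\big)\DD(Z).
\]
\end{proposition}

\begin{proof}
\emph{The trial function.} Let $p$ lie in the Voronoi cell of $z$, and let the ray from $z$ through $p$ leave the cell at $w\in\Gamma$. Using polar coordinates for $U$, set
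\[
\phi(p)=U(|p-z|,\psi(w)).
\]
On $\Gamma$ this equals $U(\rho,\psi)$ from either side, so $\phi$ is continuous. It vanishes on $Z_a$. Since $|d\psi/ds|\le1$, we have $|\nabla\phi(p)|\le|\nabla U|(|p-z|,\psi(w))$ almost everywhere. Every edge bounds two cells, and therefore
\[
\int_\T G(\phi)-K(|\nabla\phi|)\ge2\int_\Gamma\Big(A(\psi)+\int_{\rho_0(\psi)}^\rho F(r,\psi)\,r\,dr\Big)ds .
\]
We subtract $n\int_H[G(u)-K(|\nabla u|)]=12n\int_0^{\pi/6}A$ and insert Lemma~\ref{lem:torque}. The terms with $A(0)$ cancel by \eqref{sums}. The terms with $N$ have a favorable sign by \eqref{twice}. It remains to bound $\cX[F]$ from below.

\emph{Decomposition into levels.} By Lemma~\ref{lem:cell}(ii),
\[
G(U)\le\hat G(0)+\int_0^{1/2}\one_{\{y>t\}}\,\hat G'(t)\,dt,
\]
with equality for $x\ge h$. Hence $\cX[G(U)]\ge\int_0^{1/2}\hat G'\cA\,dt$.

On a ray, in the range $u(\bmid)<U<u(\bv)$, we change variables from $r$ to $t$ by $U=u(h,t)$. The function $K(g)/g$ is nondecreasing, and $\lambda_{C_t}=r|\nabla U|/U_r$. Lemma~\ref{lem:cell}(iii) therefore gives
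\[
K(|\nabla U|)\,r\,dr\ge\hat K(t)\,\lambda_{C_t}\,dt,
\]
with equality for $x\ge h$. Outside this range $K(|\nabla U|)$ is nonnegative, and it vanishes if $x\ge h$. Thus $\cX[K(|\nabla U|)]\le\int_0^{1/2}\hat K(t)\cB(C_t)\,dt$. By Lemma~\ref{lem:cell}(iv) we obtain
\begin{equation}\label{layers}
\cX[F]\ge\int_0^{1/2}\hat G'(t)\,\min\big\{\cA(t),\ \cA(t)-\tfrac\delta2\cB(C_t)\big\}\,dt .
\end{equation}

\emph{The two terms.} Lemma~\ref{lem:angle}(iii) bounds the second entry of the minimum. It also bounds the first, as follows. We have
\[
\cA(t)=\int_\Gamma\Big((h^2\tan^2\psi-t^2)_++\Big(\rho^2-\frac{t^2}{\sin^2\psi}\Big)_+-\Big(\rho_0(\psi)^2-\frac{t^2}{\sin^2\psi}\Big)_+\Big)ds-6n\int_0^{\pi/6}(h^2\tan^2\theta-t^2)_+\,d\theta ,
\]
where the first integrand is zero at $\psi=0$. So $\cA$ is locally Lipschitz, and for almost every $t$ we have $\cA'(t)=-\cB(C)$, where $C$ is the straight $t$-curve $\{y=t\}$. Lemma~\ref{lem:angle}(iii) for this curve gives
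\[
(\cA/\delta^2)'=2\delta^{-3}\big(\cA+\tfrac\delta2\cA'\big)\ge3c_0t^2\DD(Z).
\]
By \eqref{sums} and Lemma~\ref{lem:angle}(ii), $\cA(0+)=\int_{\{\psi=0\}}(h^2-\rho^2)\,ds\ge0$. Hence $\cA(t)\ge c_0t^3\delta^2\DD(Z)$. The minimum in \eqref{layers} is thus at least $c_0t^3\delta^2\DD(Z)$, and Lemma~\ref{lem:cell}(v) completes the proof.
\end{proof}

\begin{proof}[Proof of Theorems \ref{th1} and \ref{th2}]
If $Z$ is congruent to $\TT$, then $E(Z)\le nE_H$, by summing over the hexagons. So only the lower bounds need proof.

Suppose first that $a>0$ and $K(g)/g\to\infty$. Fix $s_0$ with $\Lambda(s_0)>-\infty$, and restrict \eqref{E} and \eqref{EH} to functions that equal $s_0$ on all discs. It suffices to compare these restricted suprema for each $s_0$; in Theorem~\ref{th2}(a) we take the value $s_0$ of a maximizer. We normalize $s_0=G(s_0)=\Lambda(s_0)=0$.

If $G\le0$, the zero function is optimal in both problems, and in Theorem~\ref{th2} we have $\gamma=0$. Otherwise, after the change $s\mapsto-s$ if necessary, $G$ is increasing near $0$. Let $s^*\in(0,\infty]$ be its smallest maximum point, with $s^*=\infty$ if there is none. Define $\bar G(s)=G(\min\{s,s^*\})$ for $s\ge0$ and $\bar G(s)=G'(0+)s$ for $s<0$. Truncating the competitors to $[0,s^*]$ shows that replacing $G$ by $\bar G$ changes neither restricted supremum.

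Let $g_0=\sup\{g:K(g)<\infty\}$. Choose regular pairs $(G_i,K_i)$ with a common $\gamma_0$, such that $G_i\to\bar G$ locally uniformly, $K_i\to K$ locally uniformly on $[0,g_0)$, and $K_i\to\infty$ on $(g_0,\infty)$. For this, mollify $\bar G$ and the Moreau--Yosida approximations of $K(|\xi|)$, add $s/i$ and $|\xi|^2/i$, and subtract the values at $0$. Let $u_i$ and $\phi_i$ be the functions of Proposition~\ref{prop}, and let $e_i$ be the energy of $u_i$ on $H$.

By Lemma~\ref{lem:cell}(i), $\limsup_i\max|\nabla u_i|$ is finite and at most $g_0$. So for fixed $\eps\in(0,1)$ and $i\to\infty$,
\[
\int_\T\bar G((1-\eps)\phi_i)-K((1-\eps)|\nabla\phi_i|)\ge\int_\T G_i(\phi_i)-K_i(|\nabla\phi_i|)-C\eps-o(1),
\]
with $C$ independent of $\eps$. Similarly, testing the $i$-th cell problem with $(1-\eps)w$, for any competitor $w$ of finite energy, shows that $\liminf e_i$ is at least the restricted supremum \eqref{EH}. Proposition~\ref{prop} now gives Theorem~\ref{th1}. Since $\liminf K_i^*\ge K^*$, it also gives Theorem~\ref{th2}(b).

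For Theorem~\ref{th2}(a), pass to a subsequence with $u_i\to\bar u$ uniformly. By weak lower semicontinuity, applied to $K((1-\eps)|\cdot|)$ before letting $\eps\to0$, the limit $\bar u$ is a maximizer for $\bar G$. Then $u=\min\{\bar u,s^*\}$ is a maximizer for $G$. It is symmetric, it is largest at $\bv$, and $G_i'(u_i(\bv))\to G'(u(\bv))=\min_H|G'(u)|$. This proves \eqref{stab}.

A general $K$ in Theorem~\ref{th1} is reached by applying the result to $K(g)+\eps g^2$. This lowers $E(Z)$, and the corresponding values \eqref{EH} increase to $E_H$ as $\eps\to0$.

Finally let $a=0$. Passing to a positive radius lowers $E(Z)$. Any competitor $w$ in \eqref{EH} is the uniform limit of
\[
w(0)+\operatorname{sign}(w-w(0))\,(|w-w(0)|-\eps)_+ .
\]
These functions are constant near $0$ and have smaller gradients than $w$. So the values \eqref{EH} for positive radii converge to $E_H$, and Theorems~\ref{th1} and~\ref{th2}(b) follow.
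\end{proof}

\section{Proof of Theorem \ref{th3}}

Take $K(g)=g^2/2$, $G(s)=-\frac{m-1}m(s_-)^{m/(m-1)}$ and $\Lambda(s)=-qs$. For $a>0$ write $E_a(Z)$ and $e_a$ for \eqref{E} and \eqref{EH}. The supremum $e_a$ is attained, by concavity, coercivity and elliptic regularity.

Let $\chi$ be Lipschitz and constant on each disc, and let $\mu$ be admissible. Then $\int\nabla\phi_\mu\cdot\nabla\chi=\int\mu\chi-q\sum_z\chi(z)$. Hence
\begin{multline}\label{gap}
\frac1m\int_\T\mu^m+\frac12\int_{\T\setminus Z_a}|\nabla\phi_\mu|^2-\Big\{\int_\T G(\chi)-\frac12|\nabla\chi|^2-q\sum_z\chi(z)\Big\}\\
=\int_\T\Big(\frac{\mu^m}m+\mu\chi-G(\chi)\Big)+\frac12\int_{\T\setminus Z_a}|\nabla\chi-\nabla\phi_\mu|^2 .
\end{multline}
Both integrands on the right are nonnegative. Consequently
\begin{equation}\label{limsup}
E^{\rm TF}(Z)\ge\limsup_{a\to0}\Big(E_a(Z)+\frac{nq^2}{4\pi}\log a\Big).
\end{equation}

Now consider one point on $\R^2/\TT$. Let $\phi_0$ be the potential of the constant density $q/|H|$. Let $w$ maximize the concave coercive functional $\int G(\phi_0+w)-\frac12|\nabla w|^2-qw/|H|$. Then $\phi=\phi_0+w$ solves $\Delta\phi=q\delta_0-\mu$, where $\mu=G'(\phi)$ belongs to every $L^s$ with $s<\infty$. In particular $\phi-\frac q{2\pi}\log r$ is $C^1$ near $0$. The maximum principle gives $\phi\le0$. Since $m\le2$, the function $G'$ is locally Lipschitz, and the strong maximum principle gives $\phi<0$.

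We use this $\mu$ in \eqref{gap}; the first integrand on the right then vanishes where $\chi=\phi$. Define $\chi$ by replacing $\log r$ in $\phi$ by $\log\max\{r,a\}$, and by making the regular part constant on $B_a$ with a cutoff in $B_{2a}$. The right-hand side of \eqref{gap} then tends to $0$ with $a$. By Theorem~\ref{th1}, $e_a$ equals $E_a$ on this torus. Together with \eqref{limsup} this shows that
\begin{equation}\label{ea}
e_a+\frac{q^2}{4\pi}\log a\longrightarrow e^{\rm TF}.
\end{equation}

The right-hand side of \eqref{gap} also tends to $0$ for the maximizers $\chi=u_a$ of Theorem~\ref{th2}(a). As $G$ is strictly concave on $(-\infty,0)$, it follows that $u_a\to\phi$ in $W^{1,2}_{\rm loc}$ away from the origin. The equation $-\Delta u_a=G'(u_a)$ makes the convergence locally uniform. Thus
\[
\min_HG'(u_a)=G'(u_a(\bv))\to G'(\phi(\bv))>0 .
\]
The lower bound now follows from \eqref{stab}, \eqref{limsup} and \eqref{ea}. If $Z$ is congruent to $\TT$, the periodic density $\mu$ gives equality.

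For jellium, take $G(s)=qs/|H|$ and $\mu=q/|H|$, and omit the terms $\mu^m/m$. The same argument applies, with Theorem~\ref{th2}(b) in place of Theorem~\ref{th2}(a). \qed

\section{Proofs of the Lemmas}\label{sec:lemmas}

\subsection{Proof of Lemma \ref{lem:cell}}
Let $D$ be the interior of $H_0\setminus B_a$. Its boundary consists of an arc, the wall, and parts of the base and the hypotenuse. By the maximum principle and Hopf's lemma, $u>0$ in $D$ and $u_r>0$ on the arc.

If the vector field $V$ generates a rigid motion, then $J=V\cdot\nabla u$ solves
\begin{equation}\label{jac}
\dv(\mathbb A\nabla J)+G''(u)J=0,
\end{equation}
where $\mathbb A$ is the Hessian of $K(|\cdot|)$ at $\nabla u$. Since $G''\le0$, the weak and strong maximum principles apply to \eqref{jac}.

\emph{(i)} Apply the maximum principle to the directional derivatives of the periodic function $u$. It shows that $|\nabla u|$ is largest on the circle $r=a$. The radial function that vanishes there and has flux $\gamma_0(1-r^2)/(2r)$ is a supersolution in $H\setminus B_a$, with nonnegative flux through $\partial H$. It therefore lies above $u$, which gives (i).

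\emph{(ii)} Let $M\le0$ be the minimum of $u_r$ on the part of the hypotenuse in $\partial D$; note that $u_r(\bv)=0$. On the hypotenuse $\nabla u=u_r\,(h,\frac12)$. The function $u_x$ is nonnegative on the arc and the wall, and it is even across the base. By the strong maximum principle it cannot have a negative minimum in $D$ or on the base. Hence $u_x\ge hM$ in $D$. Exchanging the roles of base and wall gives $u_y\ge M/2$.

Thus $J=hu_x+\frac12u_y\ge M$ in $D$. This function is even across the hypotenuse and equals $u_r$ there. If $M<0$, it would have a negative interior minimum in the reflected domain, although it is positive on the arc. So $M=0$ and $u_x,u_y\ge0$.

The strong maximum principle, with the same reflections, shows that these derivatives are positive in $D$. It also shows that $u_x>0$ on the open base, $u_y>0$ on the open wall, and $u_r>0$ on the open hypotenuse, outside $B_a$. Finally, $u_\theta=hu_y>0$ on the open wall and $u_\theta=0$ on the rest of $\partial D$. So $u_\theta>0$ in $D$.

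\emph{(iii)} By (ii) and the implicit function theorem, $C_t$ is a $t$-curve. In $D$ write $g=|\nabla u|$, $\mathbf e=\nabla u/g=(\cos\vartheta,\sin\vartheta)$ and $\mathbf n=(-\sin\vartheta,\cos\vartheta)$. The vector $\mathbf n$ is tangent to $C_t$ and points away from the wall. It suffices to prove that $\partial_{\mathbf n}g>0$ in $D$.

Suppose that $\partial_{\mathbf n}g=D^2u(\mathbf e,\mathbf n)$ vanishes at some $p\in D$. Choose $V$ with $V(p)=\mathbf n(p)$ and angular velocity $D^2u(\mathbf n,\mathbf n)/g$, evaluated at $p$. Then $J(p)=0$ and $\nabla J(p)=0$.

The tangential component of $V$ is constant along any line. Let $\ell_1,\ell_2,\ell_3$ be its values on the base, the wall and the hypotenuse, each oriented in the direction of increasing $u$. On the open sides $J$ has the signs of $\ell_1,\ell_2,\ell_3$. On the arc it has the sign of $V(0)\cdot(\cos\theta,\sin\theta)$, which is a nonnegative combination of $\ell_1$ and $\ell_3$ and changes sign at most once. Hence there are no four points of $\partial D$, in cyclic order, at which $J$ has alternating strict signs. Also $J\not\equiv0$, since $\ell_1=\ell_2=\ell_3=0$ would force $V=0$.

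On the other hand, by the Hartman--Wintner theorem \cite{HW}, the zero set of a nontrivial solution of \eqref{jac} divides a neighborhood of a critical zero into at least four sectors of alternating sign. By the maximum principle, each sector is joined to $\partial D$ by a curve on which $J$ keeps its strict sign, including at the endpoint. Take four consecutive sectors. By the Jordan curve theorem their curves are disjoint, and the endpoints have alternating signs in cyclic order. This is a contradiction.

So $\partial_{\mathbf n}g=g\,\partial_{\mathbf e}\vartheta$ has one sign in $D$. Follow a gradient line from a point of the open arc, where $\vartheta=\theta$. Since $u_\theta>0$, the angle $\theta$ increases along this line and $\vartheta>\theta$. Hence $\vartheta$ cannot be decreasing, and the sign is positive. In other words, the field lines are convex.

\emph{(iv)} The rotation about $\bv$ gives $J=(x-h)u_y-(y-\frac12)u_x$. This vanishes on the wall and the hypotenuse, and it is nonnegative on the base and the arc. So $J\ge0$ in $D$, which means that the distance to $\bv$ does not increase in the direction $\mathbf n$. Therefore $C'=C_t\cap H_0$ lies within distance $\delta$ of $\bv$.

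Let $\Omega=\{u>u(h,t)\}\cap H_0$. It is bounded by $C'$ and two segments through $\bv$. The divergence theorem for the field $(x,y)-\bv$ gives $2|\Omega|\le\delta|C'|$. By (iii), \eqref{EL} and the concavity of $G$,
\[
K'(u_y(h,t))\,|C'|\le\int_{C'}|\bj|=\int_\Omega G'(u)\le G'(u(h,t))\,\frac\delta2|C'| .
\]
Multiplying by $u_y(h,t)$ and using $K(g)\le gK'(g)$ gives (iv).

\emph{(v)} By (ii), $u\ge u(h,\frac14)$ at all points of $H_0$ with $r\ge r_{1/4}$. As $r_{1/4}<0.91$, symmetry gives the same inequality on the disc of radius $0.09$ about $\bv$. On this disc $-\dv\bj\ge\gamma:=G'(u(\bv))$. Comparison with a radial solution gives
\[
u(h,0.46)-u(h,0.25)\ge\int_{0.04}^{0.09}(K')^{-1}(\gamma s/2)\,ds\ge\tfrac1{20}(K')^{-1}(\gamma/50).
\]
Now use $G'(u)\ge\gamma$ and $K^*(s)\le s\,(K')^{-1}(s)$. \qed

\subsection{Proof of Lemma \ref{lem:torque}}
By \eqref{EL}, the vector field $F\cdot(-y,x)+u_\theta\,\bj$ is divergence-free in $D$. Apply the divergence theorem to the part of $D$ between the rays of angles $0$ and $\theta$. The flux through the arc is zero, and the outward flux through the wall is $-\int_0^{h\tan\theta}yF(h,y)\,dy$. Since $F=0$ in $B_a$, the counterclockwise flux through the ray of angle $\theta$ is $A(\theta)+N(\theta)$, where
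\[
N(\theta)=\int_a^{\rho_0(\theta)}\frac{K'(|\nabla u|)}{|\nabla u|}\,\frac{u_\theta^2}r\,dr .
\]
This is nonnegative, and it vanishes on the base and the hypotenuse. \qed

\subsection{Proof of Lemma \ref{lem:angle}}\label{sec:angle}
Below, $c$ denotes positive absolute constants.

\medskip
\emph{Step 1: Construction of $\psi$.} Let $\bar\psi(\rho)=[\arccos(h/\rho)]$ for $\rho\ge h$, and $\bar\psi(\rho)=0$ for $\rho<h$. Differentiating $\cos\bar\psi=(h/d)\cos s$ shows the following. If $d\ge h$, then $s\mapsto\bar\psi(d/\cos s)$ is $1$-Lipschitz. If $d<h$, then for $s\ge0$ it is at most $s$, and it has slope at least $1$ where $h<\rho<1$.

Call a Delaunay edge \emph{remote} if $\rho\ge1$ on its dual edge. For any other edge put $\beta=\arccos d$, and call the edge \emph{long} if $d\ge h$ and \emph{short} if $d<h$. Call a triangle \emph{thin} if it is obtuse, $R_T<1$, and its longest side is short. All sides of a thin triangle are short. A flag with a short side and $\alpha<0$ belongs to a thin triangle.

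We assign a number $\psi_T$ to each triangle, and to each flag whose side is not remote we assign
\[
b=\psi_T-\min\{\alpha,\beta\}.
\]
If $T$ is not thin, we set $\psi_T=\bar\psi(R_T)$. If $T$ is thin and $(T,e)$ is its flag with $\alpha<0$, we set $\psi_T=[b'+|\alpha|]$. This recursion terminates. Indeed $\alpha'\ge|\alpha|>0$, so if $T'$ is also thin, its longest side is strictly longer than $e$.

For a long side both triangles are not thin, and the Lipschitz bound gives
\begin{equation}\label{long}
b\ge0,\qquad[b+s]\le\bar\psi(d/\cos s)\quad\text{for }s\le\alpha .
\end{equation}
For a short side with $\alpha\ge0$ we claim that
\begin{equation}\label{short}
b\le0,\qquad[b+s]\ge\bar\psi(d/\cos s)\quad\text{for }0\le s\le\alpha .
\end{equation}
By the slope bound, this follows from $\bar\psi(R_T)\le\psi_T\le\min\{\alpha,\beta\}$, which is clear if $T$ is not thin. Let $T$ be thin, with angles $\alpha_1,\alpha_2>0>\alpha_3$. By induction, \eqref{short} for $T'$ gives $\bar\psi(R_T)\le\psi_T\le|\alpha_3|$. Moreover $|\alpha_3|<\alpha_i<\beta_i$ for $i=1,2$. This proves the claim.

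Define $\psi=\pi/6$ on the duals of remote edges, and $\psi=[\max\{b+s,b'-s\}]$ on the others. By \eqref{long}, \eqref{short} and the definition of $\psi_T$, every edge gives the value $\psi_T$ at the circumcenter of $T$. So $\psi$ is continuous, and (i) holds. On short edges $\psi\ge\bar\psi(\rho)$, and on long edges $\psi$ has at most one zero. This gives (ii).

\medskip
\emph{Step 2: Localization.} Fix $t$ and $C$. Put
\[
\omega_+=(1-\delta)(\rho^2-1),\qquad\omega_-=\delta(\tfrac12-\rho^2),\qquad\text{so that}\quad\omega_+-\omega_-=\rho^2-1+\tfrac\delta2 .
\]
We add $\int_\Gamma\omega_-\,ds$ to $\cA(t)-\frac\delta2\cB(C)$ and subtract its value, known from \eqref{sums}. Since $r_t^2+\delta t=1-\delta/2$, we obtain
\[
\cA(t)-\tfrac\delta2\cB(C)=\int_\Gamma\omega(\rho,\psi)\,ds+6n\nu .
\]
Here
\[
\omega=\begin{cases}
\omega_++Y&\text{if }\psi>\theta_t,\\
\omega_-+\one_{\{\rho\sin\psi>t\}}\big(\rho^2-t^2/\sin^2\psi-\delta\lambda_C(\psi)\big)&\text{if }\psi\le\theta_t,
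\end{cases}
\]
where
\[
Y=\big(t^2/\sin^2\psi-\rho^2\big)_++\delta\lambda_C(\psi)\one_{\{\rho\le r_C(\psi)\}}
\]
is nonnegative and nonincreasing in $\rho$. The constant is
\begin{align}
\nu&=-\int_0^{\theta_t}\omega_-(\rho_0)\,d\theta-\int_{\theta_t}^{\pi/6}\omega_+(\rho_0)\,d\theta\notag\\
&=\delta(ht-\tfrac12\theta_t)+(1-\delta)(\sigma_t-h\delta)=(1-\tfrac\delta2)\sigma_t-\tfrac h2\delta-\tfrac\pi{12}\delta .\label{nu}
\end{align}
We have $\theta_t\le t/h$ and $\sigma_t\ge h\delta$, so $\nu\ge\delta(ht-\frac12\theta_t)\ge ct\delta$.

We shall give each flag a number $I$, in such a way that the two numbers at an edge add up to at most the integral of $\omega$ over its dual. We then show that
\begin{equation}\label{goal}
I+\nu\ge c\,t^2\delta^2\min\{1,(d-h)^2\}
\end{equation}
for the flags of triangles that are not thin, and that $\sum(I+\nu)\ge c\delta$ over the three flags of a thin triangle. This proves (iii).

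\medskip
\emph{Step 3: Two elementary inequalities.} For $t\le y\le\frac12$ and an angle $b$, put
\begin{gather*}
k=y-t,\qquad\eps=\tfrac12-y=\delta-k,\qquad\theta_y=\arctan(y/h),\\
\alpha=\theta_y-b,\qquad R^2=h^2+y^2,\qquad d=R\cos\alpha=h\cos b+y\sin b .
\end{gather*}
Thus $|d-h|\le2|\sin b|$. The points with polar coordinates $(d/\cos s,b+s)$ form the line $L$ through $(h,y)$ with normal $(\cos b,\sin b)$. Define
\[
Q(y,b)=\nu+hk-(1-\tfrac\delta2)(\theta_y-\theta_t)+\tfrac\delta2(\alpha-R^2\sin2\alpha).
\]
The last term equals $\int_0^\alpha\omega_-\,ds$. Inserting \eqref{nu} and $R^2\sin2\alpha=2hy\cos2b-(h^2-y^2)\sin2b$ gives
\[
Q=(1-\delta)\big(\tfrac\pi6-\theta_y-h\eps\big)+\delta\Big(2hy\sin^2b-\tfrac12(b-\sin b\cos b)+\eps(1-\eps)\sin b\cos b\Big).
\]
Moreover
\[
\tfrac\pi6-\theta_y-h\eps=h\int_y^{1/2}\frac{1/4-s^2}{h^2+s^2}\,ds\ge\tfrac h3\eps^2 .
\]
We claim that
\begin{align}
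Q+\delta k\sin|b|-k^2\tan|b|&\ge c(\eps^2+t^2\delta\sin^2b)&&\text{if }\theta_y-\tfrac\pi2\le b\le0,\label{A}\\
Q+\frac{k^2\tan b}{1+\tan\theta_t\tan b}-\delta k\tan b&\ge c(\eps^2+t\delta\sin^2b)&&\text{if }0\le b\le2\theta_t.\label{B}
\end{align}

For \eqref{A}, write $x=|b|$. Then
\[
\delta k\sin x-k^2\tan x=k\eps\sin x-\frac{k^2\tan x\,\sin^2x}{1+\cos x}.
\]
Since $\tan x\le h/y$, $k\le y$ and $k\le2\delta y$, we have $k^2\tan x\le2\delta hy$. Also $k\eps-\delta\eps(1-\eps)=-w$, where $w:=(1-\delta)\eps^2\le\delta/4$. The left-hand side of \eqref{A} is therefore at least
\begin{multline*}
w\big(\tfrac h3-\sin x\cos x\big)+\tfrac\delta2(x-\sin x\cos x)+\delta hy\sin^2x\cos x\\
\ge w\big(\tfrac h3+2x-\tfrac32\sin2x\big)+\delta hy\sin^2x\cos x .
\end{multline*}
The minimum of $2x-\frac32\sin2x$ on $[0,\pi/2]$ is $\arccos\frac23-\frac{\sqrt5}2>-0.277$, while $h/3>0.288$. As $\cos x\ge y\ge t$, this proves \eqref{A}.

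For \eqref{B}, the two terms added to $Q$ equal
\[
-k\eps\tan b-\frac{k^2\sin\theta_t\sin^2b}{\cos b\cos(b-\theta_t)}\ge-k\eps\tan b-\frac{\delta k}h\sin^2b ,
\]
because $b\le\pi/3$ and $|b-\theta_t|\le\pi/6$. Next,
\begin{align*}
\delta\eps(1-\eps)\sin b\cos b-k\eps\tan b&\ge\eps\tan b\,\big((1-\delta)\eps-\delta\sin^2b\big)\\
&\ge-\tfrac12\delta^2\tan b\,\sin^4b\ge-\tfrac18\delta\sin^3b .
\end{align*}
In the last step we used $\tan b\le2h$, $\sin b\le2t/h$ and $t\delta\le1/16$. Finally, $b-\sin b\cos b\le\sin^3b$ on $[0,\pi/3]$: the difference $\sin^3b-b+\sin b\cos b$ first increases and then decreases, and it is positive at $\pi/3$. So the left-hand side of \eqref{B} is at least
\[
\tfrac h3(1-\delta)\eps^2+\delta\sin^2b\,\Big(2ht+(2h-\tfrac1h)k-\tfrac58\sin b\Big).
\]
The bracket is at least $(2h-\frac5{4h})t>t/4$, which proves \eqref{B}.

Taking $y=t$ and $b=\theta_t-\alpha$ in \eqref{A} and \eqref{B}, we also obtain
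\begin{equation}\label{low}
\nu+\tfrac\delta2(\alpha-R^2\sin2\alpha)\ge c\delta^2\qquad\text{for all }R\le r_t,\ 0\le\alpha<\pi/2 .
\end{equation}

\medskip
\emph{Step 4: Remote and long edges.} On a remote edge $\omega\ge0$, and we take $I=0$.

Let $e$ be long. By \eqref{long}, $\psi\le\bar\psi(\rho)$ on the dual edge. Suppose first that $\psi>\theta_t$ on the whole edge. Then $\omega\ge\omega_+(\rho_0(\psi))$, and \eqref{twice} gives $\int\omega\,ds\ge-2(1-\delta)(\sigma_t-h\delta)$. We give half of this bound to each flag. Then $I+\nu\ge ct\delta$ by \eqref{nu}.

Otherwise $b+b'\le2\theta_t$, so both $b$ and $b'$ lie in $[0,2\theta_t]$. The set $\{\psi\le\theta_t\}$ is an interval $[-\tau',\tau]$, with $\tau=\min\{\alpha,\theta_t-b\}$. Put $y=h\tan\psi_T$. Where $\psi=b+s<\pi/6$, the point with polar coordinates $(\rho,\psi)$ lies on the line $L$ of Step~3, below $(h,y)$. The integral of $\lambda_C\one_{\{\rho\sin\psi>t\}}$ over the part of $[-\tau',\tau]$ where $\psi=b+s$ is at most the length of the horizontal segment from $(h,t)$ to $L$. It is therefore at most $(y-t)_+\tan b$. The same holds for the other flag. Since $\omega_\pm$ are even in $s$, we may take
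\[
I=\int_0^\tau\omega_-\,ds+\int_\tau^\alpha\omega_+\,ds-\delta(y-t)_+\tan b ,
\]
with oriented integrals.

If $R_T\le r_t$, then $\tau=\alpha$ and $y\le t$. For $\alpha\ge0$, \eqref{goal} follows from \eqref{low}. For $\alpha<0$ we have $I\ge0$, because $\omega_-<0$ on a long edge.

Let $R_T>r_t$. The part $s>\beta$, if present, contributes a nonnegative amount, so we may assume that $R_T\le1$. The integral $\int_\tau^\alpha\rho^2\,ds$ is twice the area of the triangle bounded by $L$ and the rays of angles $\theta_t$ and $\theta_y$. It equals $hk+k^2\tan b/(1+\tan\theta_t\tan b)$. Hence $I+\nu$ is the left-hand side of \eqref{B}, and \eqref{goal} follows.

\medskip
\emph{Step 5: Short edges.} For a flag with $\alpha\ge0$, put
\[
I=\int_0^\alpha\omega(d/\cos s,[b+s])\,ds .
\]
For a flag with $\alpha<0$, put
\[
I=-\int_0^{|\alpha|}\omega(d/\cos s,[b'+s])\,ds .
\]
The two numbers at a short edge add up exactly to the integral of $\omega$ over its dual. By \eqref{short}, in all these integrals $\psi\le\theta_t$ implies $\rho\sin\psi\le t$, and hence $\omega=\omega_-$.

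Let $T$ be not thin, so that $\alpha\ge0$. If $R_T\le r_t$, then \eqref{low} applies. Otherwise we may again assume that $R_T\le1$, and we put $y=h\tan\psi_T$. The part of the half-plane $x\le h$ that lies beyond $L$ and above height $t$ is a triangle of area $\frac12k^2\tan|b|$. Therefore
\[
\int_{\theta_t}^{\theta_y}\max\{\rho,t/\sin\psi\}^2\,d\psi\ge hk-k^2\tan|b| .
\]
The curve $C$ passes through $(h,t)$, which lies beyond $L$ at distance $k\sin|b|$. It meets $L$ at an angle in $[\theta_t,\theta_y]$, because $r_C(\theta_y)\le\rho_0(\theta_y)=R_T$. Therefore
\[
\int_{\theta_t}^{\theta_y}\lambda_C\one_{\{\rho\le r_C\}}\,d\psi\ge k\sin|b| .
\]
Thus $I+\nu$ is at least the left-hand side of \eqref{A}, and \eqref{goal} follows.

\medskip
\emph{Step 6: Thin triangles.} Let $T$ be thin, with acute angles $\vartheta_1,\vartheta_2$, and put $\vartheta_3=\vartheta_1+\vartheta_2$. Then $|\alpha_i|=\pi/2-\vartheta_i$ for $i=1,2,3$. Put $\sigma=(\psi_T-\theta_t)_+\le\sigma_t$. Since $\psi_T\le|\alpha_3|$, we have $\sigma+\vartheta_3\le\pi/2$. Since $T$ is obtuse with longest side less than $2h$, its area satisfies $|T|\le h^2=3/4$.

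In the $i$-th integral, at angular distance $w$ from $s=|\alpha_i|$, we have
\[
\psi=(\psi_T-w)_+,\qquad\rho=\rho_i(w)=\frac{R_T\sin\vartheta_i}{\sin(\vartheta_i+w)} .
\]
The first two integrals are counted with a plus sign and the third with a minus sign. For $w\le\sigma$ we have $\rho_1\le\rho_3$, so the signed sum of the terms $Y$ is nonnegative. The signed sum of the integrals of $\omega_-$ is $\delta(\pi/4-|T|)$. Next, $\int_0^\sigma\rho_i^2\,dw=R_T^2\sin\sigma\sin\vartheta_i/\sin(\sigma+\vartheta_i)$, and the signed sum of these three numbers is
\[
\frac{R_T^2\sin\sigma\,\sin\vartheta_1\sin\vartheta_2\,\sin(2\sigma+\vartheta_3)}{\sin(\sigma+\vartheta_1)\sin(\sigma+\vartheta_2)\sin(\sigma+\vartheta_3)}\ge\frac{|T|\sin\sigma}{1+\sin\sigma}.
\]
Here we used
\begin{gather*}
|T|=2R_T^2\sin\vartheta_1\sin\vartheta_2\sin\vartheta_3,\qquad\sin(2\sigma+\vartheta_3)\ge\sin\vartheta_3,\\
2\sin(\sigma+\vartheta_1)\sin(\sigma+\vartheta_2)\le1-\cos(2\sigma+\vartheta_3)\le1+\sin\sigma .
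\end{gather*}
With \eqref{nu} we obtain
\begin{equation}\label{thin}
\sum(I+\nu)\ge(1-\tfrac\delta2)(3\sigma_t-\sigma)-\tfrac32h\delta+|T|\Big(\frac{\sin\sigma}{1+\sin\sigma}-\delta\Big).
\end{equation}
The right-hand side is concave in $\sigma$, so it suffices to check $\sigma=0$ and $\sigma=\sigma_t$.

The mean of $s^2$ on $[t,\frac12]$ is at most $\frac1{12}+\frac t3$. Jensen's inequality gives
\[
(1-\tfrac\delta2)\sigma_t=(\tfrac34+\tfrac t2)\int_t^{1/2}\frac{h\,ds}{h^2+s^2}\ge h\delta\,\frac{3/4+t/2}{5/6+t/3}\ge\tfrac9{10}h\delta .
\]
Also $\sin\sigma_t=h\delta/r_t$ and $r_t\le h(1+t)$, so that $\sin\sigma_t/(1+\sin\sigma_t)\ge\frac23\delta$. Hence the right-hand side of \eqref{thin} is at least $(\frac65h-\frac34)\delta$ for $\sigma=0$, and at least $(\frac3{10}h-\frac14)\delta$ for $\sigma=\sigma_t$. Both constants are positive. This completes the proof of Lemma~\ref{lem:angle}. \qed

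\end{document}
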